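\documentclass[reqno]{amsart}
\usepackage{geometry,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\nml}{\mathbf n}
\newcommand{\M}{\mathbf M}
\newcommand{\R}{\mathbf R}
\newcommand{\K}{\mathbf K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title[Two-phase flow with singular energy in three dimensions]{Regularity and uniqueness for a two-phase flow with singular energy in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global regularity and uniqueness, for large data in three space dimensions, for two gradient flows of the Flory-Huggins-deGennes energy with degenerate mobility: the non-local two-phase flow of Otto and E with equal mobilities, and the local equation of de Gennes. Every weak solution of finite dissipation is a strong solution at all positive times, and it is unique if the initial datum has more than $3/2$ derivatives in $L^2$. Pure phases are allowed.

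Both equations are supercritical with respect to the energy. The gap is closed by a monotonicity formula for the part of the energy that sits below a shrinking length scale.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the well-posedness of the system
\begin{subequations}\label{eq:sys}
\begin{align}
 &\partial_tc_1=\dv(c_1\nabla\mu_1),\qquad \partial_tc_2=\dv(c_2\nabla\mu_2),\qquad c_1+c_2=1,\\
 \label{eq:mu}
 &\mu_1-\mu_2=-f'(c_1)\Delta f(c_1)+\chi\big(\tfrac12-c_1\big)+\theta\log\frac{c_1}{c_2},
 \qquad f(r)=\arcsin(2r-1),
\end{align}
\end{subequations}
in a smooth, bounded and convex domain $\Omega\subset\mathbb R^3$, with $\nml\cdot(c_i\nabla\mu_i)=\nml\cdot\nabla f(c_1)=0$ on $\partial\Omega$. The constants $\chi\ge0$ and $\theta\ge0$ are arbitrary. The system describes the volume fractions of two demixing polymers \cite{EPM,OE}. It is a Wasserstein gradient flow, under the volume constraint, of the Flory-Huggins-deGennes energy
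\[
 \mathcal E=\int_\Omega\Big(\frac12|\nabla f(c_1)|^2+\frac\chi2c_1c_2+\theta(c_1\log c_1+c_2\log c_2)\Big)\,\mathrm dx .
\]
For $\theta=0$, Canc\`es and Matthes \cite{CM} constructed weak solutions by minimizing movements. We show that these solutions never develop singularities, and that they are determined by their initial data as soon as these are subcritical.

\subsection{Local and non-local dynamics}
In \eqref{eq:sys}, the total flux $v=-c_1\nabla\mu_1-c_2\nabla\mu_2$ is solenoidal. If it is required to vanish, one obtains the local model of de Gennes \cite{dG},
\begin{equation}\label{eq:local}
 \partial_tc_1=\dv\big(c_1c_2\nabla(\mu_1-\mu_2)\big),
\end{equation}
again with \eqref{eq:mu}. This is a Cahn-Hilliard equation with degenerate mobility, and \eqref{eq:sys} couples it to Darcy's law for $v$. We treat both models at once.

Weak solutions for degenerate mobilities go back to Elliott and Garcke \cite{EG}; see \cite{CMN} for the two-flux version. For \eqref{eq:local} they were recently obtained by Conti, Giorgini and Ricchi \cite{CGR}, who list uniqueness and propagation of regularity for degenerate mobilities as open problems. Weak-strong uniqueness results for related degenerate systems, such as \cite{HHL}, assume that a regular and strictly positive solution exists.

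In three dimensions the degeneracy is not the only obstacle. For the energy $\mathcal E$ with \emph{constant} mobility and without flow, global regularity is due to Schimperna and Paw\l ow \cite{SP}. But for variable non-degenerate mobilities \cite{CGGS}, and for constant mobility with Darcy flow \cite{WZ,GGW}, the available strong solutions are local in time or require a smallness condition. The reason is scaling. The leading part of the equations is invariant under $c(t,x)\mapsto c(\ell^4t,\ell x)$, so the critical Sobolev space is $H^{3/2}$, whereas the energy only controls $H^1$.

\subsection{Reformulation of the equations}
Our unknown is $u=f(c_1)\in[-\frac\pi2,\frac\pi2]$. Throughout, we abbreviate
\begin{gather*}
 z=\sin u=c_1-c_2,\qquad w=\cos u=2\sqrt{c_1c_2},\qquad T=\tan u,\\
 g=\Delta u,\qquad s=|\nabla u|^2,\qquad \nu=\frac gw,\qquad \sigma=\frac s{w^2},\qquad
 G=w\nabla\nu=\nabla g+Tg\nabla u .
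\end{gather*}
The derivatives of $u$ vanish a.e.\ on the set $\{w=0\}$ of pure phases, and all quotients by $w$ are defined as zero there. Let $\Pi$ be the orthogonal projection in $L^2$ onto the solenoidal fields tangent to $\partial\Omega$. Since
\[
 -c_1\nabla\mu_1=c_1v-c_1c_2\nabla(\mu_1-\mu_2),\qquad v=-\nabla(c_1\mu_1+c_2\mu_2)+(\mu_1-\mu_2)\nabla c_1,
\]
both models take the form
\begin{equation}\label{eq:z}
 \partial_tz+\dv J=0,\qquad J=wG+\frac\chi4w^3\nabla u-\theta w\nabla u+zv,\qquad v=-\lambda\Pi(g\nabla u),
\end{equation}
with $\lambda=1$ for \eqref{eq:sys} and $\lambda=0$ for \eqref{eq:local}. Division by $w$ gives
\begin{equation}\label{eq:u}
 \partial_tu=\A[u]:=L-v\cdot\nabla u+F,
\end{equation}
where
\[
 L=-\Delta g-Tg^2-sg,\qquad F=\theta(g-Ts)-\frac\chi4(w^2g-3zws).
\]
Note that $wL=-\dv(wG)$.

Let $H^\alpha_N$ be the domain of the power $\alpha/2$ of the Neumann Laplacian. A \emph{weak solution} with datum $u^0\in H^1$ is a function
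\[
 u\in C([0,\infty);L^2)\cap L^\infty_{\rm loc}([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^2_N),\qquad |u|\le\tfrac\pi2,
\]
with $u(t)\to u^0$ in $H^1$ as $t\downarrow0$, for which there are $G,v\in L^2_{\rm loc}([0,\infty);L^2)$ with these properties:
\begin{itemize}
\item in the sense of distributions,
\begin{equation}\label{eq:G}
 wG=\nabla(wg)-2g\nabla w;
\end{equation}
\item $v=\Pi v$, and $v+\lambda g\nabla u$ is a distributional gradient;
\item $\frac{\mathrm d}{\mathrm dt}\int z\xi=\int J\cdot\nabla\xi$ for all $\xi\in H^1$.
\end{itemize}
Square integrability of $G$ and $v$ means that the dissipation of $\mathcal E$ is finite. No energy or entropy inequality is assumed. The solutions constructed in \cite{CM} and in \cite{CGR} are of this type, see the appendix.

A function $u\in H^4_N$ with $|u|\le\frac\pi2$ is called \emph{regular} if
\[
 \M(u):=1+\|u\|_{H^4}+\|w\nu^2\|_{L^2}+\|w\sigma^2\|_{L^2}<\infty .
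\]
Each term of $\A[u]$ then belongs to $L^2$. A \emph{strong solution} on a time interval is a Lipschitz curve in $L^2$ along which $\M$ is bounded and \eqref{eq:u} holds a.e.

\subsection{Estimates}
The central estimate concerns the functional
\begin{equation}\label{eq:R}
 \R(u,\tau)=\min_{u'\in H^3_N,\ \psi=\Delta u'}\ \int_\Omega\Big(\frac12|\nabla(u-u')|^2+4\tau|\nabla\psi|^2
 +\frac{16\tau|\psi|^3}{\frac\pi2+u\operatorname{sgn}\psi+4\sqrt\tau|\psi|}\Big)\,\mathrm dx .
\end{equation}
It measures the energy of $u$ on length scales below $\tau^{1/4}$. We prove that, up to terms of lower order,
\[
 t\mapsto(t_*-t)^{-a}\,\R\big(u(t),t_*-t\big)\quad\text{is non-increasing for some }a>\tfrac14 .
\]
The value $a=\frac14$ is the scale-invariant one, so this yields a subcritical bound. The first two terms in \eqref{eq:R} form a Moreau-Yosida penalization. The third one cuts off the test function that is paired with the singular term $Tg^2$, and it does so only at the pure phase where that pairing has the unfavourable sign.

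Weights in backward time are familiar from monotonicity formulas like Struwe's \cite{St}. As in the theory of systems with a Cordes-type condition \cite{Ko}, the exponent is decided by explicit constants. Ours come from an inequality of the type introduced by Bernis \cite{Be,Gr}, which we derive by systematic integration by parts in the spirit of \cite{JM}.

The second estimate is a stability inequality for $\int(1-\cos(u-\tilde u))$. Near a pure phase, the leading part of \eqref{eq:u} is the quantum drift-diffusion equation for $\sqrt{c_i}$. The monotonicity of that equation in $L^2$ was found by J\"ungel and Pinnau \cite{JP}, and it underlies the uniqueness theories of Fischer \cite{Fi} and of Matthes, Savar\'e and Schlichting \cite{MSS}. Here the terms $sg$ and $v\cdot\nabla u$ spoil monotonicity at leading order, and the subcritical bound is what allows us to absorb them.

\subsection{Main result}
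\begin{thm}\label{thm:main}
Let $\lambda\in\{0,1\}$ and $\chi,\theta\ge0$, and let $u^0\in H^1(\Omega)$ with $|u^0|\le\frac\pi2$. A weak solution with datum $u^0$ exists, and the following holds.
\begin{itemize}
\item \emph{Regularity:} every weak solution is a strong solution on $[t_0,\infty)$ for each $t_0>0$, and
\begin{equation}\label{eq:mainreg}
 \sup_{t\ge t_0}\M(u(t))\le C\big(t_0,\|u^0\|_{H^1}\big).
\end{equation}
\item \emph{Uniqueness:} if $u^0\in H^{\alpha_0}_N$ for some $\alpha_0>\frac32$, then there is only one weak solution.
\item \emph{Stability:} if $u^0$ and $\tilde u^0$ have norm at most $K$ in $H^{\alpha_0}_N$, with $\alpha_0>\frac32$, then
\begin{equation}\label{eq:mainstab}
 \|u(t)-\tilde u(t)\|_{L^2}\le Ce^{Ct}\|u^0-\tilde u^0\|_{L^2}\qquad\text{for all $t\ge0$, with $C=C(K,\alpha_0)$}.
\end{equation}
\end{itemize}
\end{thm}
In particular, $f(c_1)$ is bounded in $C^{2,1/2}(\overline\Omega)$ for $t\ge t_0$, and weak solutions cannot branch at a positive time. For $u^0\in H^{\alpha_0}_N$, the scheme of \cite{CM} for \eqref{eq:sys} converges without passage to a subsequence.

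The theorem is confined to the de Gennes function $f$ and to equal mobilities of the two phases, while the existence result in \cite{CM} is more general in both respects. We do not claim uniqueness from $t=0$ for data that are merely in $H^1$. We also do not decide whether pure phases actually occur at positive times.

\subsection{Plan of the paper}
Section \ref{sct:prelim} contains inequalities at a fixed time. The monotonicity formula is proved in Section \ref{sct:mono} and the stability inequality in Section \ref{sct:stab}. Strong solutions are constructed in Section \ref{sct:approx}, and they are identified with arbitrary weak solutions in Section \ref{sct:end}.

\subsection{Notation}
Integrals without a domain are over $\Omega$. We write $\|\cdot\|_p$ for the norm of $L^p$, $\|\cdot\|=\|\cdot\|_2$, and $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2$ and its extensions. Further, $x_\pm=\max(\pm x,0)$. The constants $c,C>0$, and those hidden in $\lesssim$, may depend on $\Omega$, $\chi$, $\theta$ and on fixed exponents.

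\section{Preliminaries: integration by parts}\label{sct:prelim}
All functions $u$ take values in $[-\frac\pi2,\frac\pi2]$. Put
\[
 \Q=|\nabla^2u|^2+w^2\sigma^2,\qquad \V=(2g+3Ts)\nabla u+4\nabla^2u\nabla u,
\]
so that $|\V|\lesssim w\sqrt{\sigma\Q}$. By convexity of $\Omega$, the Neumann condition implies
\begin{equation}\label{eq:bdry}
 \nml\cdot\nabla^2u\nabla u\le0\quad\text{on }\partial\Omega,
\end{equation}
and hence $\|\nabla^2u\|\le\|g\|$ on $H^2_N$. For $0<\rho<1$, the identity $\int\dv(\tan(\rho u)s\nabla u)=0$ gives $\rho\|s/\cos(\rho u)\|\lesssim\|\nabla^2u\|$. Letting $\rho\uparrow1$, we get a version of the inequality of Lions and Villani \cite{LV}:
\begin{equation}\label{eq:LV}
 \|F\|^2\lesssim\int\Q\lesssim\|g\|^2\qquad\text{for }u\in H^2_N .
\end{equation}
To stay away from the pure phases we use $\kappa_\delta=\kappa(w/\delta)$, where $\kappa$ is smooth and non-decreasing, with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$. The gradient of $\kappa_\delta$ is supported in $\{\delta\le w\le2\delta\}$, and $|\nabla\kappa_\delta|\lesssim\sqrt\sigma$.

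\begin{lem}\label{lem:alg}
On any open set where $u$ is of class $H^3$ and $w>0$, we have a.e.
\begin{align}
 \label{eq:alg1}\dv(\omega\V)&\ge\omega\,(6G\cdot\nabla u+c\Q)\qquad\text{for }\omega\in\{1,\ 1/w,\ \sigma,\ \sigma^2\},\\
 \label{eq:alg2}\dv(\sigma\V)&\ge\sigma\big(6G\cdot\nabla u+4g^2+gTs+\tfrac{13}7T^2s^2+3s^2\big),\\
 \label{eq:alg3}\dv\big(\sigma^2(\V-6g\nabla u)\big)&\ge\sigma^2(c\Q-Cg^2),\\
 \label{eq:alg4}\dv\big(w^{-5/3}(Ts\nabla u+2\nabla^2u\nabla u)\big)&\ge2w^{-5/3}G\cdot\nabla u .
\end{align}
\end{lem}
\begin{proof}
Let $y=Ts$, so that $w^2\sigma^2=y^2+s^2$ and $\nabla g\cdot\nabla u=G\cdot\nabla u-gy$. In an orthonormal frame whose first vector $e$ is parallel to $\nabla u$, write
\[
 \nabla^2u=\begin{pmatrix}g-h&b^\top\\ b&\frac h2\mathbf 1+A\end{pmatrix},\qquad \operatorname{tr}A=0 .
\]
Then $\dv(Ts\nabla u)=s^2+y^2+y(3g-2h)$ and $\V\cdot\nabla u=s(6g+3y-4h)$. With $\nabla\sigma=2w^{-2}\nabla^2u\nabla u+2\sigma T\nabla u$, the product rule gives
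\begin{gather*}
 \dv(\sigma^iw^{-j}\V)=\sigma^iw^{-j}\big(6G\cdot\nabla u+3s^2+8(1+i)|b|^2+4|A|^2+Q_{ij}\big),\\
 Q_{ij}=6g^2+3gy+3y^2+6h^2-8gh-6hy+(6g+3y-4h)\big(2i(g-h+y)+jy\big).
\end{gather*}
The four forms that we need are positive definite:
\begin{align*}
 Q_{00}&=6\big(h-\tfrac{4g+3y}6\big)^2+\tfrac16(20g^2-6gy+9y^2),\\
 Q_{01}&=6\big(h-\tfrac{4g+5y}6\big)^2+\tfrac16(20g^2+14gy+11y^2),\\
 Q_{10}&=14\big(h-g-\tfrac57y\big)^2+4g^2+gy+\tfrac{13}7y^2,\\
 Q_{20}&=22\big(h-\tfrac{24g+17y}{22}\big)^2+\tfrac1{22}(84g^2+42gy+41y^2).
\end{align*}
This proves \eqref{eq:alg1} and \eqref{eq:alg2}. Inequality \eqref{eq:alg3} follows from $\dv(\sigma^2g\nabla u)=\sigma^2\big(G\cdot\nabla u+O(|g|\sqrt\Q)\big)$. The left-hand side of \eqref{eq:alg4} equals
\[
 w^{-5/3}\Big(2G\cdot\nabla u+s^2+2|\nabla^2u|^2+y\,\nabla^2u:\big(\tfrac{16}3e\otimes e-\mathbf 1\big)+\tfrac83y^2\Big).
\]
The last three terms have a non-negative sum, because $|\frac{16}3e\otimes e-\mathbf 1|^2=\frac{187}9<4\cdot2\cdot\frac83$.
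\end{proof}

\begin{lem}\label{lem:bernis}
Let $u\in H^2_N$ satisfy \eqref{eq:G} with some $G\in L^2$. Then $u\in H^3_N$, and
\begin{equation}\label{eq:bernis}
 \int_{\{w>0\}}\dv(\sigma\V)\le0,\qquad
 \|\nabla g\|^2+\int\sigma\Q+\int\frac{|g|^3}{\frac\pi2+u\operatorname{sgn}g}\lesssim\|G\|^2 .
\end{equation}
Moreover, with $\omega_K=\min(1/w,K)$ and uniformly in $K$,
\begin{equation}\label{eq:entropy}
 c\int\omega_K\Q\le-\int\omega_KG\cdot\nabla u .
\end{equation}
\end{lem}
\begin{proof}
The function $u$ is continuous. On the relatively open set $\{w>0\}\subset\overline\Omega$, relation \eqref{eq:G} says that $\nabla\nu=G/w$. So $g=w\nu$ is locally in $H^1$ there, and $u$ is locally in $H^3$, up to $\partial\Omega$.

Let $\omega=\omega_K$ or $\omega=\min(\sigma,K)$. Then \eqref{eq:alg1} holds for $\omega$, and $\int\dv(\kappa_\delta\omega\V)\le0$ by \eqref{eq:bdry}. Since $|\nabla\kappa_\delta||\V|\lesssim\Q\in L^1$, the contribution of $\nabla\kappa_\delta$ vanishes as $\delta\downarrow0$. Fatou's lemma yields $\int_{\{w>0\}}\dv(\omega\V)\le0$. For $\omega=\omega_K$ this gives \eqref{eq:entropy}. For $\omega=\min(\sigma,K)$, Young's inequality shows $\dv(\omega\V)\ge c\,\omega\Q-C|G|^2$. Letting $K\to\infty$, we obtain the first assertion in \eqref{eq:bernis} and the bound on $\int\sigma\Q$.

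In particular $g\sqrt\sigma\in L^2$. Hence $\kappa_\delta g\to g$ in $H^1$, with $\|\nabla g\|\lesssim\|G\|$. Finally, let $r=\frac\pi2\pm u$, and note that $r\ge w$. From $\int\dv(\kappa_\delta g_\pm^2\nabla u/r)=0$ we get $\int g_\pm^3/r\lesssim\int(g^2\sigma+|\nabla g|^2)$.
\end{proof}

\begin{lem}\label{lem:H4}
If $u\in H^4_N$ and $w>0$ on $\overline\Omega$, then $\M(u)\lesssim1+\|L\|$.
\end{lem}
\begin{proof}
Let $Z=\|w\nu^2\|^2$ and $P=\int|\nu||G|^2$. Then $2P=\langle L,w\nu|\nu|\rangle\le\|L\|\sqrt Z$. Integration of \eqref{eq:alg3} gives $\int\sigma^2\Q\lesssim\int\sigma^2g^2\le\|w\sigma^2\|\sqrt Z$, and therefore
\[
 \|w\sigma^2\|^2\le\int\sigma^2\Q\lesssim Z .
\]
For $0<\delta<1$ put $m=(|\nu|-\delta\sigma)_+$. We have $|\nabla\sigma|\lesssim\sqrt{\sigma\Q}/w$, and $\sigma\le|\nu|/\delta$ where $m>0$. Thus
\[
 |\nabla m|\,\sigma|\V|\lesssim\mathbf 1_{\{m>0\}}|G|\sigma^{3/2}\sqrt\Q+\delta\sigma^2\Q\lesssim\delta^{-2}|\nu||G|^2+\delta\sigma^2\Q .
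\]
From $\int\dv(m\sigma\V)\le0$ and $\dv(\sigma\V)\ge c\sigma\Q-C|G|^2$ we infer $\int|\nu|\sigma\Q\lesssim\delta^{-2}P+\delta Z$. Next, integration of $\dv(w\nu^3\nabla u)=w^2\nu^4-z\nu^3s+3\nu^2G\cdot\nabla u$ gives
\[
 Z\lesssim P+\int|\nu|\sigma g^2\lesssim\delta^{-2}P+\delta Z .
\]
For small $\delta$ it follows that $Z\lesssim P$, and so $\sqrt Z\lesssim\|L\|$. To conclude, use $|\Delta g|\lesssim|L|+w\nu^2+w\sigma^2$.
\end{proof}

\begin{lem}\label{lem:point}
Let $u$ be regular, and put $k=\M(u)^{2/5}$ and $\varrho=w^{2/5}$. Then $[w^{1/4}]_{C^{5/8}}\lesssim\M(u)^{1/4}$, and
\[
 |\nabla u|\lesssim k\varrho^{3/2},\qquad|\nabla^2u|\lesssim k^2\varrho^{1/2},\qquad|\nabla\varrho|\lesssim k,\qquad
 \|\nu\nabla u\|_6+\|\nabla g\|_6\lesssim k^{5/2}.
\]
\end{lem}
\begin{proof}
The H\"older bound is Morrey's inequality, since $\|\nabla w^{1/4}\|_8^8\le\|w\sigma^2\|^2$. Fix $x$ with $w(x)>0$ and let $\rho=\varrho(x)/k\le1$. The convex set $\Omega\cap B_\rho(x)$ contains a ball of radius $c\rho$. On this set $w\lesssim w(x)$, and hence $|u-u(x)|\lesssim w(x)$. As $H^4\subset C^{2,1/2}$, the second order Taylor polynomial at $x$ differs from $u$ there by at most $C\M(u)\rho^{5/2}=Cw(x)$. Its coefficients therefore satisfy $\rho|\nabla u(x)|+\rho^2|\nabla^2u(x)|\lesssim w(x)$. This gives the three pointwise bounds. They imply $|\nu\nabla u|^6\lesssim k^{10}w^2\nu^4$, and the bound on $\nabla g$ is Sobolev's inequality.
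\end{proof}
In particular, Lemma \ref{lem:bernis} applies to every regular $u$.

\section{A priori estimates: the monotonicity formula}\label{sct:mono}
The functional in \eqref{eq:R} is convex and continuously differentiable in $u'$, and it is coercive up to constants. So a minimizer exists. With $\psi=\Delta u'$ for that minimizer, set
\[
 r=\frac\pi2+u\operatorname{sgn}\psi,\qquad W=r+4\sqrt\tau|\psi|,\qquad \eta=\frac{4\sqrt\tau|\psi|}W\in[0,1],\qquad \Psi=(1-\eta^2)\psi .
\]
The function $\Psi$ is Lipschitz in $(u,\psi)$, so it belongs to $H^1$. At fixed $u'$, the $L^2$-gradient of the functional with respect to $u$ is $\Psi-g$, and its derivative with respect to $\tau$ is
\[
 \R_\tau=\int\Big(4|\nabla\psi|^2+(16-8\eta)\frac{|\psi|^3}W\Big).
\]

\begin{prp}\label{prp:key}
There is an $\eps_0>0$ such that, for all regular $u$ and all $\tau>0$,
\[
 \mathcal I:=\langle L-v\cdot\nabla u,\ g-\Psi\rangle+\R_\tau-\frac{\R}{4\tau}\ \ge\ \eps_0\|G\|^2 .
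\]
\end{prp}
\begin{proof}
All expressions below are written for the set $\{\psi\ge0\}$, where $r=\frac\pi2+u$, $w=\sin r$, $z=-\cos r$ and $T=-\cot r$. Those for $\{\psi<0\}$ are obtained by replacing $(u,\psi)$ by $(-u,-\psi)$, which leaves $v$ and $\V$ unchanged.

\emph{Step 1: the integrand.} Variation of $u'$ in the direction $u-u'$ gives
\[
 \|\nabla(u-u')\|^2=\tau\int\Big(8\nabla\psi\cdot\nabla(g-\psi)+16(3-\eta)\frac{\psi^2}W(g-\psi)\Big).
\]
Inserting this in \eqref{eq:R}, we find
\[
 \frac\R{4\tau}=\int\Big(\nabla g\cdot\nabla\psi+\frac{2\psi^2}W\big[(3-\eta)g-(1-\eta)\psi\big]\Big).
\]
Next, $|G|^2=|\nabla g|^2-Tg^3-sg^2+\dv(Tg^2\nabla u)$. The divergence integrates to zero, since the error caused by the cut-off $\kappa_\delta$ is dominated by $Cg^2\sigma\in L^1$. Hence
\begin{equation}\label{eq:diss}
 \langle L-v\cdot\nabla u,g\rangle=\|G\|^2+\|v\|^2 .
\end{equation}
Because $|v|^2+\Psi v\cdot\nabla u\ge-\frac14s\Psi^2$, we arrive at $\mathcal I\ge\|G\|^2+\int j$, where
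\[
 j=4|\nabla\psi|^2-\nabla g\cdot\nabla\psi-\nabla g\cdot\nabla\Psi+Tg^2\Psi+s\Psi\big(g-\tfrac14\Psi\big)
 +\frac{\psi^2}W\big[(18-10\eta)\psi-(6-2\eta)g\big].
\]
On $\{w=0\}$ we have $j\ge0$ a.e., so from now on we work in $\{w>0\}$.

\emph{Step 2: elimination of $\nabla\psi$.} Let
\[
 X=\frac\Psi r=\frac{(1+\eta)\psi}W=\frac{\eta(1+\eta)}{4\sqrt\tau},\qquad P=(1-\eta)\Big(\nabla\psi-\frac\psi r\nabla u\Big).
\]
Differentiation gives $r\nabla X=(1+2\eta)(1-\eta)P$ and
\[
 |\nabla\psi|^2-\nabla(\psi X)\cdot\nabla u=\eta^2|\nabla\psi+P|^2+(1+2\eta-\eta^2)|P|^2\ge|r\nabla X|^2 .
\]
Furthermore,
\[
 -\nabla g\cdot\nabla\Psi+Tg^2\Psi+\dv(gX\nabla u)=-\Big(\nabla g-\frac gr\nabla u\Big)\cdot r\nabla X+eg^2X,\qquad e:=1-r\cot r\ge0 .
\]
The field $(g-2\psi)X\nabla u$, extended by zero to $\{\psi<0\}$, is tangent to $\partial\Omega$. Its divergence integrates to zero, since $X$ is bounded and the cut-off error is dominated by a multiple of $(|g|+|\psi|)w\sigma\in L^1$. We add this divergence to $j$ and apply $2|x|^2-x\cdot y\ge-\frac18|y|^2$ twice:
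\begin{gather*}
 j+\dv\big((g-2\psi)X\nabla u\big)\ge-\frac18|\nabla g|^2-\frac18\Big|\nabla g-\frac gr\nabla u\Big|^2+\mathcal C_0+s\Psi\big(g-\tfrac14\Psi\big),\\
 \mathcal C_0=\frac{(1-\eta)\psi}r\Big[(18-10\eta)\psi^2-8\psi g+e(1+\eta)g^2\Big].
\end{gather*}

\emph{Step 3: elimination of $\psi$.} We claim that
\begin{equation}\label{eq:cubic}
 \mathcal C_0+s\Psi\big(g-\tfrac14\Psi\big)\ge-\frac14(Tg)_-g^2-\frac18g_-s^2-\frac{s^3}{972}.
\end{equation}
Suppose first that $g\ge\psi/4$. Then the second term on the left is non-negative. Regard $\mathcal C_0$ as an affine non-decreasing function of $e$. At $e=1$ it is non-negative, since $(18-10\eta)(1+\eta)\ge16$. At $e=0$, minimization over $\psi\ge0$ with $\eta$ fixed bounds it from below by
\[
 -\frac4{27}\,\frac{512(1-\eta)}{(18-10\eta)^2}\,\frac{g^3}r\ge-\frac{g^3}{4r},
\]
because $(18-10\eta)^2\ge320(1-\eta)$. Therefore $\mathcal C_0\ge-(1-e)_+g^3/(4r)=-\frac14(Tg)_-g^2$.

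Suppose now that $g<\psi/4$. Then $\mathcal C_0\ge\frac{1-\eta}\pi(6\psi^3+8\psi^2g_-)$. Since $(1-\eta)\psi^2\ge\frac{27}{32}\Psi^2\ge\frac\pi4\Psi^2$ and $\psi\ge\Psi$, the left-hand side of \eqref{eq:cubic} is at least
\[
 \big(\tfrac32\Psi^3-\tfrac14s\Psi^2\big)+g_-(2\Psi^2-s\Psi)\ge-\frac{s^3}{972}-\frac18g_-s^2 .
\]

\emph{Step 4: a quadratic form.} Let $I$ be the indicator function of $\{Tg<0\}$. As in Step 1, the function
\[
 \dv(-ITg^2\nabla u)=(Tg)_-g^2+I\big[(T^2-1)g^2s-2Tg\,G\cdot\nabla u\big]
\]
has integral zero. It is unchanged under $u\mapsto-u$. We add one quarter of it, and also $\frac19\dv(\sigma\V)$, whose integral is non-positive by \eqref{eq:bernis}. Put
\[
 \bp=\frac Gw,\qquad \bq=\frac{\nabla u}w,\qquad \vartheta=\frac{\sin r}r\in[0,1],\qquad \zeta=z+\vartheta\ge0,
\]
and note that $|\bq|^2=\sigma$. By \eqref{eq:alg2} and \eqref{eq:cubic}, we have $\mathcal I\ge\int w^2\mathfrak q$ with
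\begin{align*}
 \mathfrak q={}&|\bp|^2-\tfrac18|\bp-z\nu\bq|^2-\tfrac18|\bp-\zeta\nu\bq|^2-\tfrac w8\nu_-\sigma^2-\tfrac{w^2}{972}\sigma^3\\
 &+\tfrac I4\big[(z^2-w^2)\nu^2\sigma-2z\nu\,\bp\cdot\bq\big]
 +\sigma\big[\tfrac23\bp\cdot\bq+\tfrac49\nu^2+\tfrac19z\nu\sigma+\tfrac{13}{63}z^2\sigma^2+\tfrac13w^2\sigma^2\big].
\end{align*}
Completing the square in $\bp$, with $n=\frac14(z+\zeta)-\frac12Iz$, we obtain
\[
 \mathfrak q=\tfrac34\Big|\bp+\tfrac23\big(n\nu+\tfrac23\sigma\big)\bq\Big|^2+\sigma\Big[A_1\nu^2+A_2\nu\sigma-\tfrac w8\nu_-\sigma+A_3\sigma^2\Big],
\]
where
\begin{gather*}
 A_1=\tfrac49-\tfrac18(z^2+\zeta^2)+\tfrac I4(z^2-w^2)-\tfrac13n^2,\qquad A_2=\tfrac19z-\tfrac49n,\\
 A_3=\tfrac{11}{189}z^2+\big(\tfrac5{27}-\tfrac1{972}\big)w^2\ge\max\big(\tfrac{11}{189},\ \tfrac16-\tfrac19z^2\big).
\end{gather*}
It suffices to show that the last square bracket is at least $c(\nu^2+\sigma^2)$, for then $\mathfrak q\ge\eps_0|\bp|^2$.

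\emph{Case $I=0$.} We have $\zeta^2\le\frac54$. Indeed, $\zeta^2\le1+r^{-2}$ settles $r\ge2$, and $\zeta\le\max(1,\frac2\pi-\cos2)<1.06$ for $r\le2$. Hence
\[
 A_1\ge\tfrac49-\tfrac16(z^2+\zeta^2)\ge\tfrac5{72}+\tfrac16w^2,\qquad A_2=-\tfrac19\zeta .
\]
For $\nu\ge0$, the claim follows from $A_2^2\le\frac5{324}<4\cdot\frac5{72}\cdot\frac{11}{189}$. For $\nu<0$, we have $A_2\nu\ge0$ and $\frac{w^2}{64}<4\big(\frac5{72}+\frac{w^2}6\big)\frac1{18}$.

\emph{Case $I=1$.} Now $n=\vartheta/4$ and $A_2=(z-\vartheta)/9$. The elementary inequality $3\sin r\le r(2+\cos r)$ gives $\zeta\le\frac23(1+z)$, so that
\[
 A_1=\tfrac7{36}+\tfrac38z^2-\tfrac18\zeta^2-\tfrac1{48}\vartheta^2\ge\tfrac1{16}+\tfrac14z^2 .
\]
For either sign of $\nu$, the two mixed terms together are at least $-\frac18(1+|z|)|\nu|\sigma$. Finally,
\[
 4A_1A_3\ge\big(\tfrac14+z^2\big)\big(\tfrac16-\tfrac19z^2\big)\ge\tfrac1{24}+\tfrac1{36}z^2>\tfrac1{32}(1+z^2)\ge\tfrac1{64}(1+|z|)^2 .
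\]
In both cases the strict inequalities are uniform in $z\in[-1,1]$.
\end{proof}

To translate this into Sobolev norms, let $u_j$ be the coefficients of $u$ in an eigenbasis of the Neumann Laplacian, with eigenvalues $\lambda_j\ge0$. The last term in \eqref{eq:R} lies between $0$ and $4\sqrt\tau\psi^2$. Dropping it, or taking for $u'$ the projection onto the modes with $\tau\lambda_j^2\le1$, we find
\begin{equation}\label{eq:RK}
 c\sum_{\tau\lambda_j^2\ge1}\lambda_ju_j^2\le\R(u,\tau)\le\K(u,\tau):=8\sum_j\lambda_j\min(1,\sqrt\tau\lambda_j)u_j^2 .
\end{equation}
The functional $\K(\cdot,\tau)$ is continuous on $H^1$. It satisfies $\K\le8\|\nabla u\|^2$, and $\K\lesssim\tau^a\|u\|_{H^{1+2a}_N}^2$ for $0\le a\le\frac12$.

\begin{cor}\label{cor:mono}
There is an $a_0\in(\frac14,\frac12]$ with the following property. Let $\frac14<a\le a_0$ and $\frac32<\alpha<1+2a$, and let $u$ be a strong solution on an interval starting at $t_0$. Put $E=1+\|\nabla u(t_0)\|^2$. Then
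\begin{equation}\label{eq:energy}
 \frac{\mathrm d}{\mathrm dt}\|\nabla u\|^2+\|G\|^2+\|v\|^2\le C,\qquad \|\nabla u(t)\|^2\lesssim E,
\end{equation}
and for $0<\tau\le1$ and $0\le t-t_0\le1$,
\begin{equation}\label{eq:mono}
 \frac{\R(u(t),\tau)}{\tau^a}\le\frac{\R(u(t_0),\tau+t-t_0)}{(\tau+t-t_0)^a}+CE .
\end{equation}
Consequently, for all $t>t_0$,
\begin{equation}\label{eq:Halpha}
 \|u(t)\|_{H^\alpha}^2\lesssim E\big(1+(t-t_0)^{-a}\big),\qquad \|u(t)\|_{H^\alpha}\lesssim1+\|u(t_0)\|_{H^{1+2a}_N}.
\end{equation}
\end{cor}
\begin{proof}
By \eqref{eq:diss}, $\frac12\frac{\mathrm d}{\mathrm dt}\|\nabla u\|^2=-\|G\|^2-\|v\|^2-\langle F,g\rangle$. Since $u$ is bounded, $\|g\|^2\le\delta\|\nabla g\|^2+C_\delta$. Now \eqref{eq:energy} follows from \eqref{eq:LV}, \eqref{eq:bernis} and $\|\nabla u\|\lesssim\|\nabla g\|$.

The competitors $u'=u$ and $u'=0$ in \eqref{eq:R} show, with \eqref{eq:bernis}, that
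\[
 4\tau\|\nabla\psi\|^2\le\R\lesssim\tau\|G\|^2,\qquad \|\nabla u'\|\le2\|\nabla u\| .
\]
Hence $|\langle F,g-\Psi\rangle|\lesssim\|g\|^2+\|\psi\|^2\lesssim\|\nabla u\|\|G\|$.

Fix $t_*$. The function $t\mapsto\R(u(t),t_*-t)$ is locally Lipschitz for $t<t_*$, because $u$ is Lipschitz in $L^2$ and $g,\psi$ are bounded in $L^2$. It is a minimum over $u'$, so at a.e.\ $t$ its derivative can be computed with the minimizer frozen. Proposition \ref{prp:key} gives
\[
 \frac{\mathrm d}{\mathrm dt}\R=-\langle\partial_tu,g-\Psi\rangle-\R_\tau
 \le-\frac\R{4(t_*-t)}-\frac{\eps_0}2\|G\|^2+CE\le-\frac{a_0\R}{t_*-t}+CE
\]
with some $a_0>\frac14$. Integration yields \eqref{eq:mono}. By \eqref{eq:RK} and dyadic summation, a bound $\R(u,\tau)\le B\tau^a$ for all $\tau\le1$ implies $\|u\|_{H^\alpha}^2\lesssim1+B$. This proves \eqref{eq:Halpha} for $t\le t_0+1$. For later $t$, apply the first estimate on $[t-1,t]$.
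\end{proof}
From now on, $a$ and $\alpha$ are fixed as in Corollary \ref{cor:mono}. For data in $H^{\alpha_0}_N$ we choose them with $1+2a\le\alpha_0$.

\section{A stability estimate}\label{sct:stab}
Quantities formed from a second function $\tilde u$ carry a tilde. If $u\in H^3_N$ and $g^2/w\in L^1$, we regard $\A[u]$ as an element of $(H^1)'+L^1$, with $\langle-\Delta g,\xi\rangle=\int\nabla g\cdot\nabla\xi$.

\begin{prp}\label{prp:stab}
Let $u\in H^3_N$ with $g^2/w\in L^1$, and let $\tilde u$ be regular. Put $\ph=u-\tilde u$, $k=\M(\tilde u)^{2/5}$ and $\Gamma=\sqrt{w\tilde w}\,(\nu-\tilde\nu)$. Then
\begin{equation}\label{eq:stab}
 \langle\A[u]-\A[\tilde u],\sin\ph\rangle\le-\frac12\|\Gamma\|^2+C\big(k^4+k\|\ph\|_{H^3}^2+k^3\|\Delta\ph\|^2\big)\|\ph\|^2 .
\end{equation}
\end{prp}
\begin{proof}
We have $\cos\ph+T\sin\ph=\tilde w/w$ where $w>0$, and $\cos\ph-\tilde T\sin\ph=w/\tilde w$ where $\tilde w>0$. An integration by parts therefore gives
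\begin{equation}\label{eq:exact}
 \langle L-\tilde L,\sin\ph\rangle=-\|\Gamma\|^2-\int2g\tilde g(1-\cos\ph)
 -\int\sin\ph\,\big[\tilde s\Delta\ph+2g\nabla\tilde u\cdot\nabla\ph+\tilde g|\nabla\ph|^2\big].
\end{equation}
Define
\[
 N=\|\Gamma\|+k^2\|\ph\|,\qquad B=\big(k^2+k^{1/2}\|\ph\|_{H^3}+k^{3/2}\|\Delta\ph\|\big)\|\ph\| .
\]
We show that all contributions to \eqref{eq:stab} other than $-\|\Gamma\|^2$ are $\lesssim NB+B^2$. Since $N\le\|\Gamma\|+B$, this suffices. Lemma \ref{lem:point} is used for $\tilde u$ throughout, with $\varrho=\tilde w^{2/5}\le1\le k$.

\emph{Step 1: weighted bounds.} On $\{\tilde w>0\}$ we have $\Delta\ph=\sqrt{w/\tilde w}\,\Gamma+(w-\tilde w)\tilde\nu$. Hence, a.e.\ in $\Omega$,
\begin{equation}\label{eq:Dphi}
\begin{gathered}
 \varrho^2|\Delta\ph|\lesssim|\Gamma|+k^2|\ph|,\qquad |\Delta\ph\nabla\tilde u|\lesssim k|\Gamma|+|\ph||\tilde\nu\nabla\tilde u|,\\
 |\tilde g\Delta\ph|\le\sqrt{\tilde w}\,|\tilde\nu||\Gamma|+\tilde w\tilde\nu^2|\ph| .
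\end{gathered}
\end{equation}
We use the following estimate, valid in simply connected smooth domains \cite{vW}: if $\nml\cdot b=0$ on $\partial\Omega$ and $1<p<\infty$, then
\begin{equation}\label{eq:divcurl}
 \|b\|_{W^{1,p}}\lesssim\|\dv b\|_p+\|\operatorname{curl}b\|_p .
\end{equation}
From $\|\varrho\nabla\ph\|^2=-\int\ph\,(\varrho^2\Delta\ph+2\varrho\nabla\varrho\cdot\nabla\ph)$ we get $\|\varrho\nabla\ph\|\lesssim N/k$. Then \eqref{eq:divcurl} with $p=2$ gives $\|\varrho^2\nabla\ph\|_6\lesssim N$. With H\"older's inequality, we have altogether
\begin{equation}\label{eq:weighted}
 \|\varrho^2\Delta\ph\|+k\|\varrho\nabla\ph\|+k^{1/2}\|\varrho^{3/2}\nabla\ph\|_3\lesssim N .
\end{equation}

\emph{Step 2: cubic terms.} By interpolation,
\begin{equation}\label{eq:interp}
 \|\ph\|_\infty^2+\|\nabla\ph\|_3^2\lesssim\|\ph\|\,\|\ph\|_{H^3}\le k^{-1/2}B .
\end{equation}
Since $\|\tilde w\tilde\nu^2\|\le k^{5/2}$ and $3\|\ph\nabla\ph\|^2=-\int\ph^3\Delta\ph$, it follows that
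\begin{equation}\label{eq:cubes}
 \int\tilde w\tilde\nu^2|\ph|^3\lesssim B^2,\qquad \|\ph\nabla\ph\|^2\le\int|\ph|^3|\Delta\ph|\lesssim k^{-2}B^2 .
\end{equation}

\emph{Step 3: the terms in \eqref{eq:exact}.} Write $g=\tilde g+\Delta\ph$, and use \eqref{eq:Dphi}--\eqref{eq:cubes} and $|\ph|\le\pi$:
\begin{align*}
 \int\ph^2|g\tilde g|&\lesssim k^4\|\ph\|^2+\|\Gamma\|\Big(\int\tilde w\tilde\nu^2|\ph|^3\Big)^{1/2}+\int\tilde w\tilde\nu^2|\ph|^3,\\
 \int|\ph|\tilde s|\Delta\ph|&\lesssim k^2\|\ph\|\,\|\varrho^2\Delta\ph\|,\\
 \int|\ph||g\nabla\tilde u||\nabla\ph|&\lesssim k^3\|\ph\|\,\|\varrho\nabla\ph\|+k\|\Gamma\|\,\|\ph\nabla\ph\|+k^{5/2}\|\ph\|\,\|\ph\|_\infty\|\nabla\ph\|_3,\\
 \int|\ph||\tilde g||\nabla\ph|^2&\lesssim k^2\int\varrho^{1/2}|\ph||\nabla\ph|^2
 \le k^2\|\varrho\nabla\ph\|^{1/2}\|\ph\|^{1/2}\|\ph\|_\infty^{1/2}\|\nabla\ph\|_3^{3/2}.
\end{align*}
Each right-hand side is $\lesssim NB+B^2$.

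\emph{Step 4: transport.} Let $b=\Pi(\sin\ph\nabla\tilde u)$. Since $\int\sin\ph\;v\cdot\nabla\ph=0$,
\[
 -\langle v\cdot\nabla u-\tilde v\cdot\nabla\tilde u,\sin\ph\rangle=\lambda\langle b,g\nabla u-\tilde g\nabla\tilde u\rangle
 =\lambda\langle b,\Delta\ph\nabla\tilde u-\ph\nabla\tilde g\rangle-\lambda\int\nabla\ph\cdot(\nabla b)\nabla\ph .
\]
We have $\|b\|\lesssim k\|\ph\|$ and $|\operatorname{curl}b|\lesssim k\varrho^{3/2}|\nabla\ph|$. By \eqref{eq:divcurl} and \eqref{eq:weighted}, $\|b\|_{H^1}\lesssim N$ and $\|\nabla b\|_3\lesssim k^{1/2}N$. Interpolation gives $\|b\|_3\lesssim k^{-1/2}N$. So the transport terms are
\[
 \lesssim k\|b\|\,\|\Gamma\|+k^{5/2}\|b\|_3\|\ph\|+\|\nabla b\|_3\|\nabla\ph\|_3^2\lesssim NB .
\]

\emph{Step 5: terms of lower order.} The factor of $\theta$ in $\langle F-\tilde F,\sin\ph\rangle$ is
\[
 -\int\Big(\frac{\tilde w}ws+\frac w{\tilde w}\tilde s-2\cos\ph\,\nabla u\cdot\nabla\tilde u\Big)\le0 .
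\]
As $w\le\tilde w+|\ph|$, the factor of $\chi$ is bounded by a multiple of
\[
 \int\Big(k^2\ph^2+|\ph|\varrho^2|\Delta\ph|+|\ph|^3|\Delta\ph|+k|\ph|\varrho|\nabla\ph|+\varrho^{1/2}|\ph||\nabla\ph|^2+\ph^2|\nabla\ph|^2\Big).
\]
All of these terms have been estimated above.
\end{proof}

\section{Approximation by strictly mixed solutions}\label{sct:approx}
We do not know that solutions avoid the pure phases, so we add a repulsive source. For $0<\eps\le1$, consider
\begin{equation}\label{eq:reg}
 \partial_tu=\A[u]+S(u),\qquad S(u)=-\eps\cos u\int_0^u(\cos x)^{-8/3}\,\mathrm dx .
\end{equation}
Since $\frac{\mathrm d}{\mathrm du}(zw^{-5/3})=(w^2+\frac53z^2)w^{-8/3}$, the modulus of the integral lies between $\frac35|z|w^{-5/3}$ and $|z|w^{-5/3}$. It is asymptotic to the lower bound as $w\downarrow0$. It follows that
\begin{equation}\label{eq:S}
 \tfrac35\eps|z|w^{-2/3}\le|S|\le\eps w^{-2/3},\qquad S'\le-c\eps w^{-5/3},\qquad S^2\lesssim|S'| .
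\end{equation}
Let $u^0\in H^4_N$ with $|u^0|<\frac\pi2$ on $\overline\Omega$. The map $u\mapsto\A[u]+\Delta^2u+S(u)$ is smooth from the open set $\{\max|u|<\frac\pi2\}\subset H^3_N$ into $L^2$. By the theory of semilinear parabolic equations \cite[Chapter 3]{He}, \eqref{eq:reg} has a local solution that is continuous into $H^4_N$ and smooth in $t>0$. It can be continued as long as $\|u\|_{H^4}$ and $\|1/w\|_\infty$ stay bounded. Put
\[
 \beta=1-\frac\alpha4<\frac58 .
\]

\begin{lem}\label{lem:ode}
If this solution satisfies $\|u\|_{H^\alpha}\le K$ on $[t_0,t]$, then, uniformly in $\eps$,
\[
 \M(u(t))+\|S(u(t))\|+\|\partial_tu(t)\|\le C_K\Big(1+\min\big(\|\partial_tu(t_0)\|,(t-t_0)^{-\beta}\big)\Big).
\]
\end{lem}
\begin{proof}
Constants may depend on $K$. Let $\ph=\partial_tu$, $y=\|\ph\|^2$, $\M=\M(u)$ and $k=\M^{2/5}$. Interpolation between $H^\alpha$ and $H^4$ gives $\|g\|\lesssim\M^\gamma$ with $\gamma=\frac{2-\alpha}{4-\alpha}<\frac15$. By Lemma \ref{lem:point} and \eqref{eq:LV},
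\[
 \|F\|+\|v\cdot\nabla u\|+\|sg\|\lesssim k^2\|g\|\lesssim\M^{4/5+\gamma}.
\]
By \eqref{eq:alg4} and \eqref{eq:bdry}, $\langle L,S\rangle=-\eps\int w^{-5/3}G\cdot\nabla u\ge0$. Hence $\|L\|+\|S\|\lesssim\sqrt y+\M^{4/5+\gamma}$, and Lemma \ref{lem:H4} yields
\begin{equation}\label{eq:My}
 \M+\|S\|\lesssim1+\sqrt y .
\end{equation}
Apply \eqref{eq:stab} to the pair $(u+h\ph,u)$, divide by $h^2$, and let $h\to0$. This gives
\[
 y'\le-\mathcal D+Ck^4y,\qquad \mathcal D=\|\Delta\ph+Tg\ph\|^2+\int|S'|\ph^2 .
\]
On the other hand, $\langle L,\ph\rangle=-\langle g,\Delta\ph+Tg\ph\rangle-\langle sg,\ph\rangle$. Testing \eqref{eq:reg} with $\ph$ and using \eqref{eq:S}, we find
\[
 y\lesssim\M^\gamma\sqrt{\mathcal D}+\M^{4/5+\gamma}\sqrt y .
\]
For large $y$, this and \eqref{eq:My} imply $\mathcal D\ge cy^{2-\gamma}$, whereas $k^4y\lesssim y^{9/5}$. Since $2-\gamma>\frac95$, we have $y'\le-cy^{2-\gamma}$ whenever $y$ exceeds a constant. The claim follows because $\frac1{1-\gamma}=2\beta$.
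\end{proof}

We say that a curve $u$ has the \emph{smoothing property} if, for all $K$ and all $0<t_0<t$,
\begin{equation}\label{eq:smoothing}
 \sup_{[t_0,t]}\|u\|_{H^\alpha}<K\quad\Longrightarrow\quad\M(u(t))\le C_K\big(1+(t-t_0)^{-\beta}\big),
\end{equation}
with the constants from Lemma \ref{lem:ode}.

\begin{prp}\label{prp:exist}
For every $u^0\in H^1$ with $|u^0|\le\frac\pi2$, there is a weak solution that is strong on $[t_0,\infty)$ for all $t_0>0$, satisfies \eqref{eq:mainreg}, and has the smoothing property. If $u^0\in H^{1+2a}_N$, then it also satisfies
\begin{equation}\label{eq:subcrit}
 \|u(t)\|_{H^\alpha}\le C,\qquad\M(u(t))\le C(1+t^{-\beta})\qquad\text{for all }t>0,
\end{equation}
where $C$ depends on $\|u^0\|_{H^{1+2a}_N}$.
\end{prp}
\begin{proof}
We use the following compactness argument twice. Take a sequence of strong solutions of \eqref{eq:u}, or of solutions of \eqref{eq:reg} with $\eps\to0$, on a compact time interval, with $\M(u)$ and $\|\partial_tu\|$ uniformly bounded. A subsequence converges in $H^3$, uniformly in time. By Fatou's lemma the bound on $\M$ persists. The equation passes to the limit weakly on compact subsets of $\{w>0\}$, where $S\to0$. On $\{w=0\}$ both sides of \eqref{eq:u} vanish a.e. So the limit is a strong solution.

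\emph{Strictly mixed data.} Let $u^0\in H^4_N$ with $\max|u^0|<\frac\pi2$, and let $t_1>0$. Choose $K$ such that $K-1$ exceeds both $\|u^0\|_{H^\alpha}$ and the second bound in \eqref{eq:Halpha}. Let $t_\eps\le t_1$ be maximal such that the solution $u_\eps$ of \eqref{eq:reg} exists and satisfies $\|u_\eps\|_{H^\alpha}\le K$ on $[0,t_\eps)$. On this interval, Lemma \ref{lem:ode} bounds $\M(u_\eps)$, $\|\partial_tu_\eps\|$ and $\|S(u_\eps)\|$ uniformly.

By \eqref{eq:S}, $\int w^{-4/3}\le C_\eps$. If $x_0$ is a minimum point of $w$, Lemma \ref{lem:point} gives
\[
 \int\big(w(x_0)^{1/4}+C|x-x_0|^{5/8}\big)^{-16/3}\,\mathrm dx\le C_\eps .
\]
Since $\frac58\cdot\frac{16}3>3$, this bounds $w$ from below. Thus $u_\eps$ extends beyond $t_\eps$, and either $t_\eps=t_1$ or $\|u_\eps(t_\eps)\|_{H^\alpha}=K$.

By equicontinuity, $t_\eps\to t_*>0$ along a subsequence, and $u_\eps$ converges to a strong solution $u$ on $[0,t_*]$. Corollary \ref{cor:mono} gives $\|u(t_*)\|_{H^\alpha}\le K-1$. Hence $t_\eps=t_1$ for small $\eps$. A diagonal argument produces a global solution, which inherits \eqref{eq:smoothing} from Lemma \ref{lem:ode}.

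\emph{General data.} Let $u_n$ be the solutions just obtained for $u^0_n=(1-\frac1n)e^{\Delta/n}u^0$, where $e^{t\Delta}$ is the Neumann heat semigroup. By \eqref{eq:Halpha} and \eqref{eq:smoothing}, they satisfy \eqref{eq:mainreg} uniformly in $n$, and also \eqref{eq:subcrit} if $u^0\in H^{1+2a}_N$. A subsequence converges, locally uniformly in $t>0$, to a solution $u$ with the same bounds and the smoothing property. Multiplication of \eqref{eq:u} by $w$ gives \eqref{eq:z}.

By \eqref{eq:energy} and \eqref{eq:bernis}, the fields $G$, $v$ and $\nabla g$ are square integrable up to $t=0$, and $\|\nabla u(t)\|^2\le\|\nabla u^0\|^2+Ct$. Moreover, the functions $\sin u_n$ are equicontinuous into $(H^1)'$. So $u(t)\to u^0$ weakly in $H^1$, and then strongly, as $t\downarrow0$.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:main}}\label{sct:end}
We first check that division by $w$ is legitimate for weak solutions, and produces no defect on the pure phases.

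\begin{lem}\label{lem:renorm}
On bounded time intervals, every weak solution satisfies $u\in L^2(H^3_N)$, $\Q/w\in L^1(L^1)$, and $\partial_tu=\A[u]$ in $L^2((H^1)')+L^1(L^1)$.
\end{lem}
\begin{proof}
Lemma \ref{lem:bernis} gives the first assertion. It also shows $g\nabla u\in L^2(L^2)$, so that $v=-\lambda\Pi(g\nabla u)$. Since $z\in L^2(H^1)$ and $\partial_tz\in L^2((H^1)')$, we have for $H\in C^2([-1,1])$ and smooth $\xi$
\begin{equation}\label{eq:chain}
 \frac{\mathrm d}{\mathrm dt}\int H(z)\xi=\int J\cdot\nabla\big(H'(z)\xi\big).
\end{equation}
Choose $\xi=1$ and $H''=\kappa_\delta\omega_K/w^2$, with $H(0)=H'(0)=0$. Then $0\le H\le1-w\le1$, and the term with $v$ integrates to zero. Letting $\delta\downarrow0$, we obtain
\[
 -\int_0^t\!\!\int\omega_KG\cdot\nabla u\le|\Omega|+\frac\chi4\int_0^t\|\nabla u\|^2 .
\]
By \eqref{eq:entropy} and monotone convergence in $K$, the function $\Q/w$ is integrable.

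Now choose $H'=\kappa_\delta/w$ with $H(0)=0$, so that $H(z)\to u$ uniformly as $\delta\downarrow0$. The right-hand side of \eqref{eq:chain} becomes
\[
 \int\kappa_\delta\Big(\nabla g\cdot\nabla\xi+\xi\big[F-Tg^2-sg-v\cdot\nabla u\big]\Big)
 -\int g\,\big(\nabla\xi\cdot\nabla\kappa_\delta+\xi\Delta\kappa_\delta\big).
\]
The last integrand is supported in $\{\delta\le w\le2\delta\}$, and it is dominated by a multiple of $1+\Q/w$. Its integral over space and time therefore tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence is part of Proposition \ref{prp:exist}. Let $u$ be any weak solution, let $\tilde u$ be a strong solution on some interval, and put $\ph=u-\tilde u$. This function is bounded and lies in $L^2(H^1)$. By Lemma \ref{lem:renorm} and mollification in time, the chain rule applies to $\int(1-\cos\ph)$. That integral is comparable to $\|\ph\|^2$, since $|\ph|\le\pi$. Proposition \ref{prp:stab} gives
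\begin{equation}\label{eq:gronwall}
 \frac{\mathrm d}{\mathrm dt}\int(1-\cos\ph)\lesssim\big(k^4+k\|\ph\|_{H^3}^2+k^3\|\Delta\ph\|^2\big)\int(1-\cos\ph)
\end{equation}
for any $k=k(t)\ge\M(\tilde u(t))^{2/5}$. If $\tilde u$ is bounded in $H^\alpha$, interpolation between $H^{3/2}$ and $H^4$ shows
\begin{equation}\label{eq:k4}
 k\|\tilde u\|_{H^3}^2+k^3\|\Delta\tilde u\|^2\le Ck^4 .
\end{equation}

\emph{Regularity.} By Lemma \ref{lem:renorm} and Fubini's theorem, almost every $t_0>0$ satisfies
\[
 u(t_0)\in H^3_N,\qquad\int_{t_0}^{t_0+1}(t-t_0)^{-3/4}\|u(t)\|_{H^3}^2\,\mathrm dt<\infty .
\]
Let $\tilde u$ be the solution from Proposition \ref{prp:exist} that starts from $u(t_0)$ at such a time. By \eqref{eq:subcrit} we may take $k=C(1+(t-t_0)^{-2\beta/5})$, where $\frac25\beta<\frac14$. By \eqref{eq:k4}, the coefficient in \eqref{eq:gronwall} is at most $C(k^4+k^3\|u\|_{H^3}^2)$, which is integrable up to $t_0$. Gronwall's lemma gives $u=\tilde u$ on $[t_0,\infty)$.

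The time $t_0$ can be taken arbitrarily small, and $u(t_0)\to u^0$ in $H^1$. Hence $u$ is strong for positive times, satisfies \eqref{eq:mainreg}, and has the smoothing property.

\emph{Uniqueness and stability.} Let $u^0\in H^{\alpha_0}_N\subset H^{1+2a}_N$, and let $u$ be any weak solution. We now know that \eqref{eq:mono} holds for all $t_0>0$. Estimate its right-hand side by \eqref{eq:RK}, and let $t_0\downarrow0$. For $t,\tau\le1$ this gives
\[
 \tau^{-a}\R(u(t),\tau)\le(\tau+t)^{-a}\K(u^0,\tau+t)+C\big(1+\|\nabla u^0\|^2\big)\lesssim1+\|u^0\|_{H^{1+2a}_N}^2 .
\]
Together with \eqref{eq:Halpha} for $t\ge1$, this bounds $u$ in $H^\alpha$ on $[0,\infty)$. The smoothing property then yields \eqref{eq:subcrit}.

Finally, consider two weak solutions with data of norm at most $K$ in $H^{\alpha_0}_N$. Both satisfy \eqref{eq:k4} with $k=C(1+t^{-2\beta/5})$. So the coefficient in \eqref{eq:gronwall} is at most $C(1+t^{-8\beta/5})$, and $\frac85\beta<1$. Gronwall's lemma proves \eqref{eq:mainstab}, which includes uniqueness.
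\end{proof}

\appendix
\section{}
We verify that the known constructions produce weak solutions in our sense.

\begin{lem}
For $f(r)=\arcsin(2r-1)$ and unit mobilities, every limit of the minimizing movement scheme in \cite{CM} is a weak solution with $\lambda=1$ and $\theta=0$.
\end{lem}
\begin{proof}
We use the following facts from \cite[Sections 4--6]{CM} about the time-discrete solutions and their Lipschitz potentials $\mu_i$, signed as in \eqref{eq:sys}.
\begin{itemize}
\item The functions $u=f(c_1)$ are bounded in $L^\infty(H^1)\cap L^2(H^2_N)$ on bounded time intervals. Along a subsequence they converge in $L^2(H^1)$ to a continuous curve in $L^2$, and $\mathcal E(t)\le\mathcal E(0)+Ct$ in the limit.
\item The fields $\sqrt{c_i}\nabla\mu_i$ are bounded in $L^2(L^2)$. The continuity equations with fluxes $-c_i\nabla\mu_i$ and no-flux conditions hold up to an error that vanishes with the time step.
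\item The Euler-Lagrange equation $\frac w2(\mu_2-\mu_1)=g+\frac\chi4wz$ holds a.e.
\end{itemize}
The last relation gives \eqref{eq:G} with $G=\frac w2\nabla(\mu_2-\mu_1)-\frac\chi4w^2\nabla u$. It also gives
\[
 v:=-c_1\nabla\mu_1-c_2\nabla\mu_2=-g\nabla u-\nabla\big(c_1\mu_1+c_2\mu_2+\tfrac\chi8z^2\big),\qquad c_2\nabla\mu_2-c_1\nabla\mu_1=J .
\]
Both $G$ and $v$ are bounded in $L^2(L^2)$. The products $wG$, $wg$, $g\nabla w$, $g\nabla u$ and $zv$ each have one weakly and one strongly convergent factor, so these relations persist in the limit. The sum of the continuity equations gives $v=\Pi v$, and their difference gives \eqref{eq:z}. The energy bound and the continuity in $L^2$ imply $u(t)\to u^0$ in $H^1$.
\end{proof}

For $\lambda=0$, the solutions of \cite[Theorem 1.1]{CGR} are weak solutions after a constant rescaling of time and of the parameters. Their flux identity is \eqref{eq:G}. Their flux is $w$ times a square integrable field, which means $G\in L^2(L^2)$. Their energy inequality implies attainment of the datum in $H^1$. Hence Theorem \ref{thm:main} applies to them when $\Omega$ is convex.

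\end{document}
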